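\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{refconj}{Conjecture}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\title{Large Riemannian Manifolds Have at Least Euclidean Volume Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gromov conjectured that a complete Riemannian $n$-manifold with infinite filling radius satisfies $V(R)\ge\omega_nR^n$, where $V(R)$ is the supremum of the volumes of its $R$-balls and $\omega_n$ is the Euclidean constant. We prove, in every dimension, that $\limsup_{R\to\infty}V(R)/R^n\ge\omega_n$. More precisely, for each $\theta<1$ the bound $V(r)>\theta\omega_nr^n$ holds at some radius in every interval $[R,\Lambda(n,\theta)R]$. We also prove the conjectured inequality at every scale, with no loss in the constant, after averaging over radii against suitable weights.
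\end{abstract}

\maketitle

Let $(M^n,g)$ be a complete connected Riemannian manifold. We write $V(R)$ for the supremum of the volumes of its balls of radius $R$, and $\omega_n$ for the volume of the unit ball in $\R^n$. Guth \cite{Gu1} proved that $V(R)\ge\delta(n)R^n$ whenever the filling radius of $M$ is at least $R$. His constant $\delta(n)$ is very small, and he drew attention to the following conjecture about the right one.

\begin{refconj}[Gromov \cite{G1}]
If $M$ has infinite filling radius, then $V(R)\ge\omega_nR^n$ for all $R$.
\end{refconj}

In this paper we obtain the constant $\omega_n$. The price is that we must either move the radius by a bounded factor or average over radii. We do not prove the conjecture at a single prescribed radius.

We work with the Uryson width $\UW_{n-1}(M)$. This is the infimal $W$ for which $M$ maps continuously to an $(n-1)$-dimensional polyhedron with fibers of diameter at most $W$. The filling radius is at most the Uryson width \cite[Appendix 1]{G2}, so our results apply to manifolds of large filling radius.

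\begin{theorem}
For every $n$ and every $0<\theta<1$ there is a number $\Lambda=\Lambda(n,\theta)$ with the following property. If $\UW_{n-1}(M)>\Lambda R$, then $V(r)>\theta\omega_nr^n$ for some $r\in[R,\Lambda R]$. In particular, if $M$ has infinite filling radius, then
$$\limsup_{R\to\infty}V(R)/R^n\ge\omega_n.$$
\end{theorem}

The second result is an exact inequality, with equality for $\R^n$.

\begin{theorem}
Let $f(r)=\int e^{-r^2/2\sigma^2}d\nu(\sigma)$, where $\nu$ is a non-zero finite positive measure on $(0,\infty)$. Suppose that $r^{-1}\log f(r)\to0$ as $r\to\infty$. If $\UW_{n-1}(M)=\infty$, then
$$\sup_{x\in M}\int_Mf(d(x,y))\,dy\ \ge\ \int_{\R^n}f(|z|)\,dz.$$
\end{theorem}

For instance, we may take $f(r)=(1+r^2/a^2)^{-p}$ with $p>n/2$, or $f(r)=e^{-(r/a)^\alpha}$ with $0<\alpha<1$, at any scale $a>0$. The integral on the left equals $\int_0^\infty|B(x,r)|\,|f'(r)|\,dr$. So Theorem 2 is Gromov's inequality averaged over $r$, with the same center $x$ used for all radii.

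Under a mild assumption on the large-scale geometry, a single Gaussian is allowed.

\begin{theorem}
Suppose that one of the following holds.

(a) $\UW_{n-1}(M)=\infty$ and $\liminf_{r\to\infty}r^{-1}\log V(r)=0$.

(b) $M$ has compact subsets of arbitrarily large Uryson $(n-1)$-width, and $M$ admits a Lipschitz coarse embedding into a Hilbert space.

Then for every $\sigma>0$,
$$\sup_{x\in M}\int_Me^{-d(x,y)^2/2\sigma^2}dy\ \ge\ (2\pi\sigma^2)^{n/2}.$$
\end{theorem}

Here are some consequences that mention neither width nor filling radius.

\begin{corollary}
If $M$ is uniformly contractible, then $\limsup_{R\to\infty}V(R)/R^n\ge\omega_n$.
\end{corollary}

\begin{corollary}
Let $M$ be a closed aspherical manifold with systole greater than $6\Lambda(n,\theta)R$. Then $V(r)>\theta\omega_nr^n$ for some $r\in[R,\Lambda R]$.
\end{corollary}

\begin{corollary}
Let $M$ be the universal cover of a closed aspherical manifold whose fundamental group coarsely embeds in a Hilbert space. Then the conclusion of Theorem 3 holds for every $\sigma>0$.
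\end{corollary}

Hyperbolic groups, linear groups and amenable groups all satisfy this embedding condition; see \cite{NY}.

\vskip5pt
\centerline{\bf Earlier estimates}

Guth extended his theorem to Uryson width in \cite{Gu2}. Further extensions and a much shorter proof appear in \cite{LLNR} and \cite{Pa}. Nabutovsky \cite{Na} obtained a constant with $\delta(n)^{1/n}$ of order $1/n$, while $\omega_n^{1/n}$ has order $1/\sqrt n$. For recent progress on the non-sharp hyperbolic analogue, see Zhang \cite{Z}.

The Euclidean constant has been reached for special classes of manifolds. Burago and Ivanov \cite{BI} proved the conjecture asymptotically for universal covers of tori. Corollary 1 extends their inequality from periodic metrics on $\R^n$ to all uniformly contractible manifolds. Chodosh and Vikman \cite{CV} recently proved the conjecture at every radius for universal covers of closed surfaces of positive genus. They average the areas of balls against a measure supplied by uniformization.

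\vskip5pt
\centerline{\bf Relation to scalar curvature}

On the universal cover of a closed manifold,
$$(2\pi\sigma^2)^{-n/2}\int e^{-d(x,y)^2/2\sigma^2}dy=1-\tfrac16Sc(x)\sigma^2+O(\sigma^4).$$
So Corollary 3 rules out positive scalar curvature on the manifolds it covers, including tori of every dimension. That consequence is known: positive scalar curvature has recently been excluded on all closed aspherical manifolds and shown to bound Uryson width \cite{O1,O2}. The hypotheses of our theorems give no control of curvature, and our proof uses neither curvature, minimal hypersurfaces, nor Dirac operators.

\vskip5pt
\centerline{\bf Outline of the argument}

Suppose that Gaussian integrals on $M$ are smaller than the Euclidean ones. In Section 1 we turn this into a partition of unity whose members violate the Euclidean logarithmic Sobolev inequality, on average, at every point.

We then take a map $F_0$ from $M$ to a Euclidean space of high dimension which separates distant points. In Section 3 we move it a bounded distance to a map $F$ that is balanced with respect to the partition. Each member of the partition transports its image optimally to a Gaussian, and at each point the resulting forces cancel a restoring force. In Sections 2 and 4 we differentiate this equation. If $dF$ had rank $n$ on a set of positive measure, the logarithmic Sobolev inequality could not be violated there. So the image of $F$ has dimension at most $n-1$, and the width of $M$ is bounded. Section 5 constructs $F_0$, and Section 6 treats open manifolds.

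Several ingredients have a history. Transport proofs of sharp isoperimetric and logarithmic Sobolev inequalities go back to Knothe, Gromov and Cordero-Erausquin \cite{CE}. Brendle \cite{Br} showed that the Gaussian inequality for submanifolds is independent of the codimension; see also \cite{BE}. Our Lemma 2 is a pointwise version of this for Lipschitz maps. The gain function of Section 1 resembles Perelman's $\mathcal W$-functional \cite{Pe} with the curvature term removed. Balanced maps are relatives of the barycenter maps of Besson, Courtois and Gallot \cite{BCG}. The restoring force plays the role of the prescribed mean curvature in Gromov's $\mu$-bubbles.

Balls are closed, and $|K|$ denotes the volume of $K$. The width of a subset of $M$ is measured with the distance $d$ of $M$. We use the Hilbert--Schmidt norm for differentials. We write $H(X)=-\int\rho\log\rho$ for the entropy of a random point with density $\rho$, relative to Riemannian or Lebesgue measure, and $D(\cdot\|\cdot)$ for relative entropy. For random vectors, $\Cov(U,W)=\E[(U-\E U)\cdot W]$. Finally,
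$$\Theta_\sigma(x,K)=(2\pi\sigma^2)^{-n/2}\int_Ke^{-d(x,y)^2/2\sigma^2}dy.$$

\section{Gaussian covers}

Let $K\subset M$ be a compact set of positive volume. A \emph{Gaussian cover} of $K$ at scale $\sigma$ consists of a finite set $Y\subset M$ and, for each $y\in Y$, a weight $w_y>0$ and a positive continuous probability density $\rho_y$ on $K$. Put
$$c(x,y)=\frac{d(x,y)^2}{2\sigma^2},\qquad \chi_y(x)=\frac{w_ye^{-c(x,y)}}{\sum_{y'}w_{y'}e^{-c(x,y')}}.$$
The $\chi_y$ form a Lipschitz partition of unity on $K$. The vector $\nabla\log\chi_y$ is $-\nabla c(\cdot,y)$ minus its mean with respect to the weights $\chi_y$. A variance is at most a second moment, so almost everywhere
\begin{equation}\label{fisher}
\frac{\sigma^2}2\sum_y\chi_y|\nabla\log\chi_y|^2\le\sum_y\chi_y\,c(\cdot,y).
\end{equation}
The \emph{gain} of the cover is the continuous function
$$\Gamma(x)=\frac1\sigma\Big(n+\frac n2\log(2\pi\sigma^2)+\sum_y\chi_y(x)\big[\log\rho_y(x)-c(x,y)\big]\Big).$$
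The normalization is chosen so that the family of all translates of a Gaussian in $\R^n$ has gain zero.

A \emph{mixed cover} is a finite list of Gaussian covers of $K$, with scales $\sigma_a$ and gains $\Gamma_a$, together with weights $\lambda_a>0$ of sum $1$. Its gain is $\sum\lambda_a\Gamma_a$ and its scale is $\max\sigma_a$.

\begin{lemma}
For all $s,\epsilon>0$ there is a mixed cover of $K$ of scale at most $s$ whose gain satisfies
$$\Gamma(x)>-\frac2s\log\Theta_s(x,K)-\epsilon\qquad\text{for every }x\in K.$$
\end{lemma}

\begin{proof}
The gains of mixed covers of scale at most $s$ form a convex subset of $C(K)$. Suppose the lemma fails. By the Hahn--Banach theorem there is a probability measure $m$ on $K$ such that
\begin{equation}\label{sep}
A:=\sup\int\Gamma\,dm\le-\frac2s\int\log\Theta_s(x,K)\,dm(x)-\epsilon,
\end{equation}
where the supremum is over Gaussian covers of scale at most $s$.

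Write $H(m)$ for the entropy of $m$, with $H(m)=-\infty$ if $m$ has no density. By the variational formula for entropy, $-H(m)=\sup\int\log r\,dm$, the supremum being over positive continuous probability densities $r$ on $K$. Covers with a single point $y$ therefore show that $H(m)$ is finite.

For $\sigma>0$ define
$$\Psi(\sigma)=H(m)-\frac n2\log(2\pi\sigma^2)-\min_\pi\Big(D(\pi\|m\otimes m)+\int c\,d\pi\Big),$$
where $\pi$ runs over the couplings of $m$ with itself. The minimizer has the form $\pi=a(x)b(y)e^{-c(x,y)}\,m\otimes m$. Here $a$ and $b$ are positive continuous functions on $K$ with
$$a(x)\int e^{-c(x,y)}b(y)\,dm(y)=1,\qquad b(y)\int e^{-c(x,y)}a(x)\,dm(x)=1.$$
This is the standard solution of the Schr\"odinger system; see \cite{Nu}. The minimum is a concave function of $\sigma^{-2}$. So $\Psi$ is locally Lipschitz, and for almost every $\sigma$,
\begin{equation}\label{env}
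\sigma\Psi'(\sigma)=2\int c\,d\pi-n.
\end{equation}

We now build a cover from $\pi$. Choose $r$ as above so that $D(m\|r)=-H(m)-\int\log r\,dm$ is very small. By Pinsker's inequality, $r$ is close to $m$ in total variation. Let $\rho_y$ be the probability density proportional to $a\,e^{-c(\cdot,y)}r$. Its normalizing factor is uniformly close to $b(y)$. Hence $\int\log\rho_y(x)\,d\pi(x,y)$ is as close as we like to $D(\pi\|m\otimes m)-H(m)$.

For the weights $w_y$, take a finitely supported weak approximation to the measure $b\,m$. Since $\rho_y(x)$ is jointly continuous, $\sigma\int\Gamma\,dm$ is then as close as we like to
$$n+\frac n2\log(2\pi\sigma^2)+D(\pi\|m\otimes m)-H(m)-\int c\,d\pi=n-\Psi-2\int c\,d\pi.$$
By \eqref{env} this number is $-(\sigma\Psi)'$. Therefore
\begin{equation}\label{ode}
(\sigma\Psi)'\ge-A\sigma\qquad\text{for almost every }\sigma\le s.
\end{equation}

Next, $\Psi$ is bounded below as $\sigma\to0$. Divide $K$ into at most $C\sigma^{-n}$ Borel sets $Q$ of diameter at most $\sigma$. The coupling $\sum_Qm|_Q\otimes m|_Q/m(Q)$ has relative entropy at most $\log(C\sigma^{-n})$ and cost at most $1/2$, which gives the bound. Integrating \eqref{ode} from $0$ to $s$, we get $\Psi(s)\ge-As/2$.

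Finally, let $(X,X')$ have the law $\pi$ at scale $s$. Then $H(m)-D(\pi\|m\otimes m)$ is the conditional entropy $H(X|X')$. Jensen's inequality gives
$$H(X|X')-\E\,c(X,X')\le\E\log\int_Ke^{-c(x,X')}dx.$$
Since $X'$ has law $m$, this says that $\Psi(s)\le\int\log\Theta_s(x,K)\,dm$. Together with $\Psi(s)\ge-As/2$, it contradicts \eqref{sep}.
\end{proof}

\section{Optimal transport near a point}

Let $\gamma$ be the standard Gaussian measure on $\R^N$. Let $\gamma_L$ be $\gamma$ conditioned on the ball $B(0,L)$, and put $\epsilon_L=-\log\gamma(B(0,L))$.

Let $F:K\to\R^N$ be Lipschitz and let $\rho$ be a positive continuous probability density on $K$. A \emph{plan} for $(F,\rho)$ is a random pair $(X,\xi)$, where $X$ has density $\rho$ and $\xi$ has law $\gamma_L$, such that $\E[F(X)\cdot\xi]$ is as large as the laws of $F(X)$ and $\xi$ permit. Its \emph{force} is the bounded function
$$b(x)=\E[\xi\mid X=x].$$

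We need a lower bound for the derivative of $b$. This function is only measurable, so we define the derivative by a covariance. By the theorems of Lusin and Whitney \cite{EG}, almost every point $x$ is a density point of a compact set $A\subset K$ on which $F$ agrees with a $C^1$ map and $b$ is continuous. The same can be arranged for finitely many other Lipschitz or measurable functions at once.

Suppose that $dF_x$ has rank $n$. Write $dF_x=JP$, where $P$ is a positive symmetric operator on $T_xM$ and $J:T_xM\to\R^N$ is a linear isometry. Fix $\epsilon'>0$. Truncating and rescaling a Gaussian gives a random vector $U\in T_xM$ with bounded, compactly supported density, mean zero, covariance matrix $P^{-1}$, and
$$H(U)\ge\frac n2\log(2\pi e)-\frac12\log\det P-\epsilon'.$$
Let $X_t$ be $\exp_x(tU)$ conditioned to lie in $A$. For $u:A\to\R^N$ set
$$\langle F,u\rangle_t=t^{-2}\Cov(F(X_t),u(X_t)).$$
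Suppose that $u$ and a real function $\phi$ agree on $A$ with $C^1$ functions, and that $\phi(x)=0$. As $t\to0$, Taylor expansion gives
\begin{equation}\label{taylor}
\langle F,u\rangle_t\to\tr(J^Tdu_x),\qquad\langle F,\phi b\rangle_t\to b(x)\cdot J\nabla\phi(x).
\end{equation}

We will use the following theorem.

\begin{reftheorem}[Fathi \cite{Fa}]
Let $W$ and $S$ be random vectors in $\R^n$ with finite second moments and finite entropies, and suppose that $\E W=0$. Then they can be coupled so that
$$\E[W\cdot S]\ge H(W)+H(S)-n\log2\pi.$$
\end{reftheorem}

In \cite{Fa} this is written as the bound $2D(W\|\gamma)+2D(S\|\gamma)$ for the squared Wasserstein distance. Expanding the squares gives the form above.

\begin{lemma}
In this situation, for every $\sigma>0$,
$$\liminf_{t\to0}\langle F,b\rangle_t\ge\frac1\sigma\Big(n+\frac n2\log(2\pi\sigma^2)+\log\rho(x)+\frac{|b(x)|^2}2-\epsilon_L-2\epsilon'\Big).$$
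\end{lemma}

\begin{proof}
Given $X_t$, draw $\xi_t$ from the conditional law of $\xi$ given $X=X_t$. Then
$$\Cov(F(X_t),\xi_t)=t^2\langle F,b\rangle_t,\qquad \E\xi_t\to b(x).$$
Relative entropy decreases under a Markov kernel, so
\begin{equation}\label{dp}
D(\xi_t\|\gamma)\le D(X_t\|\rho)+\epsilon_L=-H(X_t)-\log\rho(x)+\epsilon_L+o(1).
\end{equation}

Split $\xi_t$ into $S=J^T\xi_t$ and its component $S'$ orthogonal to the image of $J$. We have
$$H(\xi_t)=-D(\xi_t\|\gamma)+\frac N2\log2\pi+\frac12\E|S|^2+\frac12\E|S'|^2.$$
Comparing $S'$ with the standard Gaussian centered at $\E S'$ gives
$$H(S')\le\frac{N-n}2\log2\pi+\frac12\E|S'|^2-\frac12|\E S'|^2.$$
Subtract, and use \eqref{dp} and $\E|S|^2\ge|\E S|^2$. The dimension $N$ cancels:
\begin{equation}\label{cond}
H(S|S')\ge H(X_t)+\log\rho(x)+\frac n2\log2\pi+\frac{|b(x)|^2}2-\epsilon_L-o(1).
\end{equation}

Let $W=J^T(F(X_t)-\E F(X_t))$. On $A$ near $x$, the map $J^TF$ agrees with a $C^1$ diffeomorphism whose differential at $x$ is $P$. Hence
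\begin{equation}\label{ent}
H(W)=H(X_t)+\log\det P+o(1),\qquad H(X_t)=n\log t+H(U)+o(1).
\end{equation}

A compactly supported coupling maximizes correlation if and only if it is concentrated on the subdifferential of a convex function \cite{Vi}. The law of $(F(X_t),\xi_t)$ is absolutely continuous with respect to that of $(F(X),\xi)$. So it too maximizes correlation for its marginals.

We compare it with another coupling. Make $X_t$ independent of $S'$. Conditionally on $S'$, couple $\sigma t^{-2}W$ with $S$ by Fathi's theorem. The components orthogonal to the image of $J$ then contribute nothing to the covariance. Therefore
$$\sigma\langle F,b\rangle_t\ge H(W)+n\log(\sigma t^{-2})+H(S|S')-n\log2\pi.$$
Insert \eqref{cond}, \eqref{ent} and the lower bound for $H(U)$. The terms $\log t$ and $\log\det P$ cancel, and the stated inequality remains.
\end{proof}

\section{Balanced maps}

Fix $\kappa>0$. Let $\Phi$ be the radial convex function on the open ball of radius $1/2$ with
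$$\nabla\Phi(u)=\frac{2\kappa u}{1-2|u|}.$$
It tends to infinity at the boundary, and we set $\Phi=\infty$ outside. The eigenvalues of its Hessian are $2\kappa(1-2|u|)^{-1}$ and $2\kappa(1-2|u|)^{-2}$. Since $(1-2|u|)^{-1}=1+|\nabla\Phi|/\kappa$, we have
\begin{equation}\label{hess}
2\kappa\le\nabla^2\Phi\le4\kappa+4|\nabla\Phi|^2/\kappa.
\end{equation}

\begin{lemma}
Let $K$ be compact and let $F_0:K\to\R^N$ be Lipschitz. Let $\{\phi_e\}$ be a finite Lipschitz partition of unity on $K$. For each $e$, let $\rho_e$ be a positive continuous probability density on a compact set $K_e\subset K$ containing the support of $\phi_e$, and let $L_e>0$. Then there are a Lipschitz map $F$ with $|F-F_0|<1/2$, and plans from $(F,\rho_e)$ to $\gamma_{L_e}$ with forces $b_e$, such that almost everywhere
\begin{equation}\label{balance}
\sum_e\phi_eb_e=-\nabla\Phi(F-F_0).
\end{equation}
\end{lemma}

\begin{proof}
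We first solve a smoothed problem. Fix $t>0$ and a standard Gaussian vector $Z$. Let $F$ be continuous, and let $X_e$ have density $\rho_e$ and be independent of $Z$. By Brenier's theorem there is a convex function $\tilde\psi_e$ on $\R^N$, unique up to a constant, whose gradient pushes the law of $F(X_e)+tZ$ to $\gamma_{L_e}$. It is $L_e$-Lipschitz. Put $\psi_e(z)=\E\tilde\psi_e(z+tZ)$. By the stability of optimal transport \cite{Vi}, $\psi_e$ depends continuously on $F$, locally uniformly and up to a constant.

Let $\mathcal TF(x)$ be the unique point $z$ which minimizes
\begin{equation}\label{min}
\sum_e\phi_e(x)\psi_e(z)+\Phi(z-F_0(x)).
\end{equation}
It satisfies $\nabla\Phi(z-F_0(x))=-\sum\phi_e(x)\nabla\psi_e(z)$. The right side has norm at most $\max L_e$. So $u=z-F_0(x)$ stays in a fixed smaller ball, on which $\nabla\Phi$ is Lipschitz.

Subtract the equations at two points $x,x'$ and pair the difference with $z-z'$. Since each $\nabla\psi_e$ is monotone and $\nabla^2\Phi\ge2\kappa$, we get
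$$2\kappa|u-u'|^2\le C\,d(x,x')\big(|z-z'|+|u-u'|\big).$$
Thus $\mathcal TF$ has a Lipschitz bound independent of $F$ and $t$. Schauder's theorem gives a fixed point $F_t$.

For this fixed point, let $\xi_e^t=\nabla\tilde\psi_e(F_t(X_e)+tZ)$. Then $\E[\xi_e^t\mid X_e=x]=\nabla\psi_e(F_t(x))$, so these conditional means satisfy \eqref{balance} for $F_t$. Let $t\to0$ along a subsequence for which $F_t$ converges uniformly and the laws of $(X_e,\xi_e^t)$ converge weakly. By stability of optimal couplings, the limits are plans for the limit map $F$. The conditional means converge weak-$*$ in $L^\infty(K_e)$ to the forces of these plans. The right side of \eqref{balance} converges uniformly, so the equation passes to the limit.
\end{proof}

\section{Positive gain forces the rank to drop}

\begin{lemma}
Let $0<\delta\le1$ and $\beta=\frac1{15}\sqrt{\delta/n}$. Let $K\subset M$ be compact and let $F_0:K\to\R^N$ be Lipschitz. Let $\eta_i\ge0$ be finitely many Lipschitz functions on $K$ with $\sum\eta_i^2=1$. For each $i$, choose a compact set $K_i\subset K$ containing the support of $\eta_i$, and a mixed cover of $K_i$ with scale $s_i$ and gain $\Gamma_i$. Suppose that for almost every $x\in K$ there is a number $s\in(0,1]$ such that

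A. $|dF_0|\le\beta/s$ and $\sum|\nabla\eta_i|^2\le\beta^2/s^2$ at $x$;

B. $s_i\le s$ and $\Gamma_i(x)\ge\delta/s$ whenever $\eta_i(x)>0$.

Then there is a Lipschitz map $F$ with $|F-F_0|<1/2$ whose differential has rank less than $n$ almost everywhere.
\end{lemma}

\begin{proof}
Use indices $e=(i,a,y)$, where $a$ runs over the Gaussian covers in the $i$th mixed cover and $y$ runs over the points of the cover $a$. Put $\phi_e=\eta_i^2\lambda_a\chi_y$, $K_e=K_i$ and $\rho_e=\rho_y$. Choose $L_e$ so large that $\epsilon_{L_e}/\sigma_a\le\delta/10$. Apply Lemma 3 with $\kappa=32\sqrt n\beta$. Extend $b_e$ by zero outside $K_e$, and write $v=\sum\phi_eb_e$.

Suppose that $dF$ has rank $n$ on a set of positive measure. Choose a point $x$ in this set, and a compact set $A$ as in Section 2 which works for all the functions involved. We may assume that \eqref{balance} holds on $A$, that A and B hold at $x$, and that each $K_e$ contains $A$ or is disjoint from it. We may also assume that $\nabla\eta_i(x)=0$ whenever $\eta_i(x)=0$. We estimate $\langle F,v\rangle_t$ in two ways.

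First, by \eqref{balance} and \eqref{taylor}, it converges to
$$-\tr(J^T\nabla^2\Phi\,JP)+\tr(J^T\nabla^2\Phi\,dF_0).$$
The first term is non-positive, since the trace of a product of two positive matrices is non-negative. We bound the second using \eqref{hess}, $|\nabla\Phi|=|v|$ and $|J|=\sqrt n$. This gives
\begin{equation}\label{upper}
s\lim\langle F,v\rangle_t\le\sqrt n\beta\Big(4\kappa+\frac{4|v|^2}\kappa\Big)=128n\beta^2+\frac{|v|^2}8.
\end{equation}

Second, write $\phi_eb_e=\phi_e(x)b_e+(\phi_e-\phi_e(x))b_e$. Apply Lemma 2 with $\sigma=\sigma_a$ to the first term and \eqref{taylor} to the second. Then let $\epsilon'\to0$. We find that $\lim\langle F,v\rangle_t$ is at least
\begin{equation}\label{sum}
-\frac\delta{10}+\sum_e\frac{\phi_e}{\sigma_a}\Big(n+\frac n2\log(2\pi\sigma_a^2)+\log\rho_e+\frac{|b_e|^2}2\Big)+\sum_eb_e\cdot J\nabla\phi_e.
\end{equation}
Everything here is evaluated at $x$.

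Fix $(i,a)$, write $\sigma=\sigma_a$, and let $\bar b=\sum_y\chi_yb_y$. Since $\sum_y\nabla\chi_y=0$, we can subtract $\bar b$ from each force. Using \eqref{fisher},
$$\sum_yb_y\cdot J\nabla\chi_y=\sum_y\chi_y(b_y-\bar b)\cdot J\nabla\log\chi_y\ge-\frac1{2\sigma}\sum_y\chi_y|b_y-\bar b|^2-\frac1\sigma\sum_y\chi_yc(x,y).$$
Also $\sum\chi_y|b_y|^2=\sum\chi_y|b_y-\bar b|^2+|\bar b|^2$. So the terms of \eqref{sum} belonging to $(i,a)$ add up to at least $\lambda_a$ times
$$\eta_i^2\Big(\Gamma_a+\frac{|\bar b|^2}{2\sigma}\Big)+2\eta_i\,\bar b\cdot J\nabla\eta_i\ \ge\ \eta_i^2\Big(\Gamma_a+\frac{|\bar b|^2}{4\sigma}\Big)-4\sigma|\nabla\eta_i|^2.$$
The vector $v$ is the average of the vectors $\bar b$ with weights $\eta_i^2\lambda_a$. Summing over $(i,a)$ and using A, B and $s\le1$, we get
\begin{equation}\label{lower}
s\lim\langle F,v\rangle_t\ge\frac{9\delta}{10}+\frac{|v|^2}4-4\beta^2.
\end{equation}
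Since $128n\beta^2+4\beta^2\le\frac{132}{225}\delta<\frac{6}{10}\delta$, the right side of \eqref{lower} exceeds the right side of \eqref{upper} by more than
\begin{equation}\label{margin}
\frac{3\delta}{10}+\frac{|v|^2}8.
\end{equation}
This is a contradiction.
\end{proof}

The next lemma converts the rank bound into a width bound.

\begin{lemma}
Let $K$ be a closed subset of $M$. Let $F$ be a map from $K$ to a Hilbert space which, on each compact set, is Lipschitz and has values in a finite-dimensional subspace. Suppose that $dF$ has rank less than $n$ almost everywhere, and that $|F-F_0|<1/2$. Suppose also that $|F_0(x)-F_0(x')|<5/4$ implies $d(x,x')\le W$. Then $\UW_{n-1}(K)\le W$.
\end{lemma}

\begin{proof}
By the area formula, $F(K)$ has $n$-dimensional Hausdorff measure zero. By Szpilrajn's theorem \cite[Chapter VII]{HW}, its covering dimension is at most $n-1$. So it has a locally finite open cover of multiplicity at most $n$ by sets of diameter less than $1/4$. Compose $F$ with a map to the nerve of this cover. If $x$ and $x'$ lie in the same fiber, then $|F(x)-F(x')|<1/4$. Hence $|F_0(x)-F_0(x')|<5/4$ and $d(x,x')\le W$.
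\end{proof}

\section{Thick and thin regions}

Theorems 1, 2 and 3(a) all follow from the next estimate.

\begin{prop}
Let $0<\delta\le1$, $\epsilon=\frac1{150}\sqrt{\delta/n}$ and $T\ge10n/\epsilon$. Let $\sigma_k\in(0,1]$ be finitely many scales, and let $\mu_k>0$ be weights of sum $1$. Suppose that $V(4T)\le e^{\epsilon T}$ and that
$$\sum_k\mu_k\Theta_{\sigma_k}(x,B(x,4T))\le e^{-\delta}\qquad\text{for every }x\in M.$$
Then $\UW_{n-1}(M)\le4T$.
\end{prop}

We have no lower bound on the volumes of balls. In a region where they are tiny, there may be no slowly varying partition of unity at scale $T$. But in such a region Lemma 1 provides a large gain at a small scale, and this pays for the large gradient.

\begin{proof}[Proof for closed $M$]
Let $p=\epsilon T\ge10n$, and define
$$u(x,y)=\max\{1-d(x,y)/T,\,0\},\qquad Z(x)=\int u(x,y)^{2p}dy,\qquad\ell(x)=-\frac1p\log Z(x).$$
The function $\ell$ measures how thin $M$ is near $x$.

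Divide $M$ into a locally finite family of Borel sets $Q_\alpha$ of diameter at most $T$, and choose $y_\alpha\in Q_\alpha$. Put
$$g_\alpha(x)=\Big(\int_{Q_\alpha}u(x,y)^{2p}dy\Big)^{1/2},\qquad f_\alpha=g_\alpha/\sqrt Z.$$
Then $\sum f_\alpha^2=1$, and $f_\alpha$ is a Lipschitz function supported in $B_\alpha=B(y_\alpha,2T)$. By the Cauchy--Schwarz and H\"older inequalities,
$$\sum_\alpha|\nabla g_\alpha|^2\le\epsilon^2\int_{B(x,T)}u^{2p-2}dy\le\epsilon^2Z^{1-1/p}V(T)^{1/p}\le\epsilon^2e^{1+\ell}Z.$$
It follows that $\sum|\nabla f_\alpha|^2\le\epsilon^2e^{1+\ell}$ and $|\nabla\ell|^2\le4p^{-2}\epsilon^2e^{1+\ell}$.

Now cut according to the value of $\ell$. For $j\ge0$, let $\zeta_j(t)=\cos\frac\pi2(t-j-2)$ on $[j+1,j+3]$ and $\zeta_j=0$ elsewhere, except that $\zeta_0=1$ on $(-\infty,2]$. Then $\sum\zeta_j^2=1$ and $\sum(\zeta_j')^2\le\pi^2/4$. For $i=(j,\alpha)$, set $\eta_i=\zeta_j(\ell)f_\alpha$, discarding those functions that vanish identically. We have $\sum\eta_i^2=1$ and
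$$\sum_i|\nabla\eta_i|^2\le\epsilon^2e^{1+\ell}(1+\pi^2/p^2)\le4\epsilon^2e^{\ell}.$$
Let $F_0=(\eta_i)_i$ and $s(x)=\min\{1,e^{3-\ell(x)}\}$. Then $s|dF_0|\le2e^{3/2}\epsilon\le\beta$, so condition A of Lemma 4 holds.

For $i=(j,\alpha)$ take $K_i=B_\alpha$. We choose the mixed cover as follows.

Suppose that $j=0$. Apply Lemma 1 at each scale $\sigma_k$, and mix the resulting covers with weights proportional to $\mu_k\sigma_k$. For $x\in B_\alpha$ we have $B_\alpha\subset B(x,4T)$, so Jensen's inequality gives $\sum\mu_k\log\Theta_{\sigma_k}(x,B_\alpha)\le-\delta$. Since $\sum\mu_k\sigma_k\le1$, we obtain a mixed cover of scale at most $1$ and gain at least $\delta$.

Suppose that $j\ge1$. Apply Lemma 1 at scale $e^{-j}$. If $\eta_i(x)>0$, then $\ell(x)>j+1$, and so $|B(x,T/2)|\le4^pZ(x)\le4^pe^{-p(j+1)}$. Using $|B_\alpha|\le e^p$, $p\ge10n$ and $T\ge150p$, we find that
$$\Theta_{e^{-j}}(x,B_\alpha)\le e^{nj}\Big(4^pe^{-p(j+1)}+e^{p}\exp(-T^2e^{2j}/8)\Big)\le e^{-1}.$$
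So we can arrange that the gain at all such points is at least $e^j$.

In both cases, wherever $\eta_i>0$ the scale is at most $e^{-j}$ and the gain is at least $\delta e^j$. At such a point $\ell<j+3$, so $e^{-j}\le s(x)$. Thus condition B holds.

Lemma 4 now gives a map $F$. If $|F_0(x)-F_0(x')|<5/4<\sqrt2$, then the unit vectors $F_0(x)$ and $F_0(x')$ are not orthogonal. So $x$ and $x'$ lie in a common ball $B_\alpha$, and $d(x,x')\le4T$. Lemma 5 finishes the proof.
\end{proof}

\section{Open manifolds}

If $M$ is not compact, the construction of Section 5 still gives functions $\eta_i$ and mixed covers satisfying A and B. There are now infinitely many indices, but the family is locally finite, and $F_0$ takes values in $\ell^2$. Our transport maps need finite-dimensional targets. We therefore add a second restoring force, which keeps distant coordinates equal to zero.

Let $r(x)$ be the distance to a base point. Put $\epsilon_1=\delta/20$, and choose $D>2T+\pi/(2\epsilon_1)$. The $k$th \emph{block} consists of the finitely many indices $i=(j,\alpha)$ with $kD\le r(y_\alpha)<(k+1)D$. Write $z^{(k)}$ for the corresponding component of $z\in\ell^2$. Define
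$$\tau_k(x)=\tan\Big(\epsilon_1\operatorname{dist}\big(r(x),[kD-2T,(k+1)D+2T]\big)\Big)$$
when the argument is less than $\pi/2$, and $\tau_k(x)=\infty$ otherwise. These functions have three properties.

1. If $\tau_k(x)>0$, then $F_0^{(k)}(x)=0$.

2. At most three $\tau_k$ are finite at a point. Only finitely many are finite somewhere on a given compact set.

3. Where $\tau_k$ is finite, $|\nabla\tau_k|\le\epsilon_1(1+\tau_k^2)$.

For each $e$, let $E_e$ be the finite-dimensional sum of the blocks for which $\tau_k$ is finite somewhere on $K_e$. We carry out the transport for $\rho_e$ inside $E_e$. In \eqref{min}, we add the convex term $\sum_k\tau_k(x)|z^{(k)}|$, with $\infty\cdot0=0$. The minimizer at a point of $K_e$ then lies in $E_e$.

Suppose that $z$ minimizes $v\cdot z+\Phi(z-F_0(x))+\sum\tau_k(x)|z^{(k)}|$. If $\tau_k=0$, then $v^{(k)}=-(\nabla\Phi)^{(k)}$. If $\tau_k>0$ and $z^{(k)}=0$, then $(\nabla\Phi)^{(k)}=0$ by property 1. If $z^{(k)}\ne0$, then
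\begin{equation}\label{block}
v^{(k)}=-(\nabla\Phi)^{(k)}-\tau_k\,z^{(k)}/|z^{(k)}|.
\end{equation}
When $\tau_k>0$, the two terms on the right point in the same direction, again by property 1. Consequently
\begin{equation}\label{blockbound}
|\nabla\Phi|\le|v|,\qquad\sum_{k:\,z^{(k)}\ne0}\tau_k^2\le|v|^2.
\end{equation}

Now we follow the proof of Lemma 3. The total force is locally bounded in terms of the numbers $L_e$. By \eqref{blockbound}, on a compact set we can replace each $\tau_k$ by $\min\{\tau_k,C\}$ for large $C$ without changing the minimizer. These truncations are Lipschitz, and the subdifferential of the added term is monotone. So the same argument gives local Lipschitz bounds independent of $F$ and $t$.

The Schauder--Tychonoff theorem, for the topology of locally uniform convergence, gives a fixed point. We let $t\to0$ along a diagonal sequence. The minimizing property is a variational inequality which is linear in the force, so it survives weak-$*$ limits. We obtain a map $F$ and plans with forces $b_e$ such that, for almost every $x$, the point $F(x)$ minimizes the expression above with $v=\sum\phi_e(x)b_e(x)$.

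In the proof of Lemma 4, the lower bound \eqref{lower} is unchanged. For the upper bound, choose $A$ so that the same blocks of $F$ are non-zero at all of its points. Only these blocks contribute to $\langle F,v\rangle_t$, and on them \eqref{block} holds. The $\nabla\Phi$ term is estimated as before, using $|\nabla\Phi|\le|v|$.

The new term is $-\sum_k\tr\big(J^Td(\tau_kF^{(k)}/|F^{(k)}|)\big)$. The part in which $\tau_k$ is not differentiated is non-positive, because the norm is convex. By properties 2 and 3 and by \eqref{blockbound}, the remaining part is at most
$$\sum_{k:\,F^{(k)}\ne0}|\nabla\tau_k|\le\frac{3\delta}{20}+\frac{|v|^2}{20}.$$
Since $s\le1$, this is covered by the margin \eqref{margin}. So $dF$ has rank less than $n$ almost everywhere, and Lemma 5 applies with $K=M$. This proves the Proposition for all complete manifolds.

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem 1]
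Choose $r_0\in(0,1)$ with $\theta(1+r_0^n)\le\sqrt\theta$. Let $\delta=\min\{1,-\frac12\log\theta\}$, and let $\epsilon$ be as in the Proposition. Choose $T\ge10n/\epsilon$ so that $\omega_n(4T)^n\le e^{\epsilon T}$, and put $\Lambda=4T/r_0$.

After scaling, $R=r_0$. Suppose that $V(r)\le\theta\omega_nr^n$ for all $r\in[r_0,4T]$. Then $V(4T)\le e^{\epsilon T}$, and $V(\min\{r,4T\})\le\theta\omega_n(r^n+r_0^n)$ for all $r$. Since $\omega_n\le(2\pi)^{n/2}$,
$$\Theta_1(x,B(x,4T))\le(2\pi)^{-n/2}\int_0^\infty\theta\omega_n(r^n+r_0^n)\,re^{-r^2/2}dr\le\theta(1+r_0^n)\le e^{-\delta}.$$
The Proposition gives $\UW_{n-1}(M)\le4T=\Lambda R$. For the last assertion, let $R\to\infty$ and then $\theta\to1$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $A$ be the supremum on the left, and suppose that $A$ is less than the Euclidean integral. The function $f$ is positive and decreasing, so $V(r)\le A/f(r)$. Hence $r^{-1}\log V(r)\to0$.

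By rounding the scales $\sigma$ down, we can find a finite sum $f_1=\sum\nu_ke^{-r^2/2\sigma_k^2}\le f$ whose Euclidean integral $I$ is greater than $A$. The weights $\mu_k=\nu_k(2\pi\sigma_k^2)^{n/2}/I$ have sum $1$, and
$$\sum_k\mu_k\Theta_{\sigma_k}(x,M)\le A/I<1\qquad\text{for every }x.$$
Rescale so that all $\sigma_k\le1$. The Proposition applies for all sufficiently large $T$, so $\UW_{n-1}(M)$ is finite. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Rescale so that $\sigma=1$. If the conclusion fails, then $\Theta_1(x,M)\le e^{-\delta}$ for all $x$ and some $\delta\in(0,1]$. In case (a), there are arbitrarily large $T$ with $V(4T)\le e^{\epsilon T}$, and the Proposition gives a contradiction.

In case (b), multiply the coarse embedding by a small constant to get a map $G$ with Lipschitz constant at most $\beta/\sqrt n$. There is a number $W$ such that $|G(x)-G(x')|<2$ implies $d(x,x')\le W$. Let $K\subset M$ be any compact set of positive volume. Compose $G$ with a finite-dimensional orthogonal projection to get a map $F_0$ with $|F_0-G|<1/4$ on $K$. Then $|dF_0|\le\beta$. By Lemma 1, $K$ has a mixed cover of scale at most $1$ and gain at least $\delta$. Apply Lemma 4 with the single function $\eta=1$ and with $s=1$, and then apply Lemma 5. We get $\UW_{n-1}(K)\le W$ for every such $K$, contrary to (b).
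\end{proof}

\begin{proof}[Proofs of the corollaries]
We recall why a uniformly contractible manifold has compact subsets of arbitrarily large width. Suppose that a compact domain $K$ has a map $\pi$ to a finite $(n-1)$-complex $P$ with fibers of diameter at most $W$. Subdivide $P$ finely and work one skeleton at a time. Uniform contractibility gives a map $\psi:P\to M$ and a homotopy from $\psi\circ\pi$ to the inclusion. The tracks of the homotopy have diameter at most some $W'$ which is independent of $K$.

If $K$ contains $B(x,W'+1)$, then $\psi\circ\pi$ induces a non-zero map from $H_n(K,\partial K;\mathbb Z_2)$ to $H_n(M,M\setminus\{x\};\mathbb Z_2)$. This is impossible, since it factors through $P$.

Corollary 1 now follows from Theorem 1. For Corollary 3, note that the universal cover is uniformly contractible. A coarse embedding of the group extends, by an equivariant partition of unity, to a Lipschitz coarse embedding of the universal cover. So Theorem 3(b) applies. Corollary 2 follows from Theorem 1 and Gromov's inequality \cite{G2} that the filling radius of a closed aspherical manifold is at least one sixth of its systole.
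\end{proof}

\section{Two questions}

Our argument uses Gaussians in an essential way. In \eqref{fisher}, normalizing the partition of unity costs nothing, because a variance is at most a second moment. We know no comparable statement for the characteristic functions of balls.

\begin{ques}
Can the interval $[R,\Lambda R]$ in Theorem 1 be replaced by the single radius $R$, keeping the hypothesis $\UW_{n-1}(M)>\Lambda R$?
\end{ques}

A positive answer would prove Gromov's conjecture in full.

The hypotheses (a) and (b) of Theorem 3 serve only to produce the map $F_0$. Theorems 1 and 2 need no such hypothesis, because a counterexample to either one would automatically have slow volume growth at the relevant scales.

\begin{ques}
Does the conclusion of Theorem 3 hold for every complete manifold with infinite filling radius?
\end{ques}

\end{document}
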